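# THE RATIONAL CONNECTEDNESS OF THE MODULI SPACE OF CURVES OF GENUS 16

Claude

*Autonomous unpublished manuscript*

**0. Introduction.** We show that the moduli space $\mathcal M_{16}$ of complex curves of genus 16 is rationally connected (theorem 4.2). Hence $\mathcal M_g$ is rationally connected for every $g\le 16$. For pointed curves we show that $\mathcal M_{14,3}$ is unirational (theorem 5.2) and that $\mathcal M_{15,1}$ and $\mathcal M_{15,2}$ are rationally connected (theorem 6.1).

The result in genus 16 builds on the recent theorem of Farkas and Verra that $\mathcal M_{16}$ is uniruled, [FV], which we quote and do not reprove. The results on pointed curves are independent of that theorem. We have not been able to decide whether $\mathcal M_{16}$ is unirational.

Let us recall the history. Unirationality of $\mathcal M_g$ is due to Severi for $g\le 10$, to Sernesi for $g=12$, [S], to Chang and Ran for $g=11,13$, [CR], and to Verra for $g=14$, [V]. Bruno and Verra showed that $\mathcal M_{14,2}$ is unirational and deduced that $\mathcal M_{15}$ is rationally connected, [BV]. This has been the highest genus in which rational connectedness was known. An argument of Chang and Ran for the uniruledness of $\mathcal M_{16}$ was found by Tseng to contain an error, [T], and that question was settled in [FV]. The spaces $\mathcal M_{15,2}$ and $\mathcal M_{14,3}$ were known to be uniruled, [Be], [AB]. In the opposite direction, $\mathcal M_g$ is of general type for $g\ge 22$, [HMu], [EH1], [FJP], and for $g=19,20$, [F].

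The proof in genus 16 runs as follows. If $\overline{\mathcal M}_{16}$ is not rationally connected, its rational quotient has positive dimension, so there is a divisor $D$ missing the general fibre. By uniruledness this fibre meets the boundary divisor $\Delta_0$. Now $\Delta_0$ is covered by rational curves $\Gamma$, coming from pencils on complete intersections of four quadrics in $\mathbf P^6$, with
$$\Gamma\cdot\lambda=22,\qquad \Gamma\cdot\delta_0=143 .$$
A very general $\Gamma$ lies in a general fibre, so $D\cdot\Gamma=0$. Thus $D$ has slope $143/22=13/2$, the slope of the canonical class. The canonical class is then effective, which is impossible on a uniruled variety.

In genus 14 we use the linkage of [V], together with the classical device of pairs of points conjugate with respect to a system of quadrics. In genus 15 we join a general 2-pointed curve to a boundary stratum dominated by $\overline{\mathcal M}_{14,3}$. The idea of reaching a unirational stratum along rational curves comes from [BV].

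*Notations and conventions.*

- We work over $\mathbf C$. A variety is rationally connected if a smooth projective model of it is.
- A very general point is a point outside a countable union of proper closed subsets.
- Divisor classes have rational coefficients, and $\lambda,\psi_i,\delta_i$ are the usual classes on the moduli stack, [ACG]. In the pointed case the class of the divisor of irreducible nodal curves is $\delta_{irr}$.
- Intersection numbers with a pencil are degrees of pull-backs to $\mathbf P^1$.

**1. Auxiliary results on chains of rational curves.** In this section $X=\overline{\mathcal M}_{g,n}$. This is a projective variety with finite quotient singularities, so it is normal, $\mathbf Q$-factorial and log terminal. Two points of $X$ are *equivalent* if they coincide or are joined by a connected chain of rational curves.

(1.1) **THEOREM** *(1) There are a dense open set $X^o\subset X$ and a proper surjective morphism $\pi:X^o\to Z$ onto a variety, whose very general fibre is an equivalence class.*

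*(2) If $Z$ is a point, then $X$ is rationally connected.*

Part (1) is due to Campana and to Kollár, Miyaoka and Mori. It holds for every normal projective variety, [K, IV.5.2]. Part (2) is the theorem of Hacon and McKernan that a rationally chain connected projective variety with log terminal singularities is rationally connected, [HMc]. After shrinking, we assume that $Z$ is affine.

(1.2) **DEFINITION** *An irreducible closed subvariety $Y\subset X$ is horizontal if $Y\cap X^o$ dominates $Z$.*

(1.3) **LEMMA** *Let $Y,Y'\subset X$ be irreducible closed subvarieties, with $Y$ horizontal.*

*(1) The equivalence class of a very general $p\in Y$ is the fibre of $\pi$ through $p$.*

*(2) If a very general point of $Y$ is equivalent to some point of $Y'$, then $Y'$ is horizontal.*

*(3) If $Y$ is rationally connected, so is $X$.*

PROOF The fibres which are not equivalence classes lie over countably many proper closed subsets of $Z$. The preimages of these subsets in $Y\cap X^o$ are proper closed subsets, and (1) follows. In (2), the fibre through a very general $p\in Y$ meets $Y'$, and the points $\pi(p)$ are dense in $Z$. In (3), all points of $Y$ are equivalent, so $Y$ lies in one fibre by (1). Then $Z$ is a point and 1.1(2) applies. ∎

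(1.4) **LEMMA** *If $\dim Z>0$, there is a prime divisor $D\subset X$, not contained in the boundary, which is disjoint from the general fibre of $\pi$.*

PROOF Let $h$ be a non constant regular function on $Z$. The function $h\circ\pi$ has infinitely many non empty level sets. They are pairwise disjoint and of pure codimension one in $X^o$. So one of them has a component which is not in the boundary. Let $D$ be its closure in $X$. Then $D$ meets only fibres lying over one level set of $h$. ∎

**2. A criterion for rational connectedness.** In this section $X=\overline{\mathcal M}_g$ with $4\le g\le 19$. Thus the boundary divisors $\Delta_i$ have $i\le 9$. By [HMu] the canonical class is
$$K=13\lambda-2\delta_0-3\delta_1-2\sum_{i\ge2}\delta_i ,$$
and pluricanonical forms on the smooth locus of $X$ extend to a desingularization. In particular, *if $X$ is uniruled, no positive multiple of $K$ is effective.*

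Let $D\subset X$ be a prime divisor not contained in the boundary, and write
$$D\equiv a\lambda-\sum_{i\ge 0} b_i\delta_i .$$
We have $a>0$. Indeed $\lambda$ is ample on $\mathcal M_g$, and there are complete curves in $\mathcal M_g$ which meet $D$ and are not contained in it, [HMo, chapter 2]. Moreover Farkas and Popa, [FP, Theorem 1.1], prove that
$$b_1\ge 12b_0-a,\qquad b_i\ge(6i+18)b_0-(i+1)a\quad(2\le i\le 9).\tag{2.1}$$

(2.2) **LEMMA** *If $X$ is uniruled, then $\Delta_0$ is horizontal.*

PROOF We can assume $\dim Z>0$. Let $D$ be as in 1.4 and let $F$ be a very general fibre of $\pi$. Then $F$ is a complete equivalence class disjoint from $D$. Since $X$ is uniruled, $F$ contains a complete curve. The class of $D$ on $\mathcal M_g$ is the ample class $a\lambda$, so this curve is not contained in $\mathcal M_g$. Hence $F$ contains a point $p$ of some $\Delta_i$.

Suppose $i\ge1$. Fixing the genus $g-i$ part of the curve $p$ and varying the other part, we get a morphism $\overline{\mathcal M}_{i,1}\to X$ whose image contains $p$ and meets $\Delta_0$. For $i\le9$ the space $\overline{\mathcal M}_{i,1}$ is unirational, see [L]. So this image lies in $F$. In all cases $F$ meets $\Delta_0$. ∎

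(2.3) **PROPOSITION** *Assume that $X$ is uniruled and that through a general point of $\Delta_0$ there passes a rational curve $\Gamma$ with*
$$\Gamma\cdot K\ge0,\qquad\Gamma\cdot\delta_0>0,\qquad\Gamma\cdot\delta_i=0\quad(i\ge1).$$
*Then $X$ is rationally connected.*

PROOF Otherwise $\dim Z>0$, and we take $D$ as in 1.4. By 2.2 and 1.3(1), the equivalence class of a very general point of $\Delta_0$ is a fibre of $\pi$ disjoint from $D$. The curve $\Gamma$ through that point lies in this fibre. Therefore
$$0=D\cdot\Gamma=a\,(\Gamma\cdot\lambda)-b_0\,(\Gamma\cdot\delta_0).$$
By assumption $13\,\Gamma\cdot\lambda\ge2\,\Gamma\cdot\delta_0>0$. Since $a>0$, it follows that $b_0>0$ and $a/b_0\le13/2$.

Replace $D$ by the positive rational multiple for which $b_0=2$. Then $a\le13$, and 2.1 gives $b_1\ge11$ and $b_i\ge23-i\ge14$ for $i\ge2$. Hence all coefficients in
$$K\equiv D+(13-a)\lambda+(b_1-3)\delta_1+\sum_{i\ge2}(b_i-2)\delta_i$$
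are non negative. A positive multiple of $\lambda$ is effective, so the same is true of $K$. This contradicts the uniruledness of $X$. ∎

**3. Curves of degree 19 and genus 15 in $\mathbf P^6$.** Let $\mathcal H$ be the Hurwitz space of pairs $(C,A)$, where $C$ has genus 15 and $|A|$ is a pencil defining a simply branched cover of degree 9. It is irreducible of dimension 43 and it dominates $\mathcal M_{15}$.

(3.1) **THEOREM** (Bruno–Verra, Farkas–Verra) *Let $(C,A)\in\mathcal H$ be general.*

*(1) $\omega_C\otimes A^{-1}$ embeds $C$ in $\mathbf P^6$, and the quadrics through $C$ define a smooth complete intersection $S$ of four quadrics. One has $\mathcal O_C(C)\cong A$, and $|C|$ is a base-point-free net defining a finite morphism $f:S\to\mathbf P^2$.*

*(2) Every member of a general pencil in $|C|$ is integral, and it is smooth or has one node as its only singularity.*

*(3) The family of all $(C,A,x,y)$, with $x\neq y$ in one divisor of $|A|$, is irreducible and dominates $\mathcal M_{15,2}$.*

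For (1) see [BV, Theorem 3.11] and [FV, section 2]. For (2) see [FV, Proposition 3.3] and its proof, and for (3) see [FV, section 3]. It follows from (2) that only finitely many members of the net fail to have the property stated there. A general member of $|C|$, with its normal bundle, is again a point of $\mathcal H$ giving the surface $S$. So we can always assume that $C$ is general in its net.

We have $\omega_S=\mathcal O_S(1)$ and
$$K_S^2=16,\quad K_S\cdot C=19,\quad C^2=9,\quad\chi(\mathcal O_S)=8,\quad c_2(S)=80 .$$
Let $(C,A,x,y)$ be general as in (3). The preimages of the lines through $f(x)=f(y)$ form a pencil with nine simple base points. Blowing them up and marking the exceptional sections over $x$ and $y$, we obtain a rational curve $\Gamma_2$ through a general point of $\overline{\mathcal M}_{15,2}$. By (2) it meets no boundary divisor except $\Delta_{irr}$. The standard formulae give
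$$\Gamma_2\cdot\lambda=8+14=22,\qquad\Gamma_2\cdot\delta_{irr}=80+9+4\cdot14=145,\qquad\Gamma_2\cdot\psi_1=\Gamma_2\cdot\psi_2=1.\tag{3.2}$$
Gluing the two sections gives a rational curve $\Gamma$ through a general point of $\Delta_0\subset\overline{\mathcal M}_{16}$. All the curves it parametrizes are irreducible, and
$$\Gamma\cdot\lambda=22,\qquad\Gamma\cdot\delta_0=145-1-1=143,\qquad\Gamma\cdot\delta_i=0\quad(i\ge1).\tag{3.3}$$
This is the curve of [FV, Theorem 2].

**4. The rational connectedness of $\mathcal M_{16}$.** The remaining ingredient is the main theorem of [FV].

(4.1) **THEOREM** (Farkas–Verra) *$\overline{\mathcal M}_{16}$ is uniruled.*

(4.2) **THEOREM** *$\mathcal M_{16}$ is rationally connected.*

PROOF By 3.3 we have $\Gamma\cdot K=13\cdot22-2\cdot143=0$. Together with 3.3 and 4.1, this verifies all the assumptions of proposition 2.3. ∎

The results recalled in the introduction and the standard properties of rationally connected varieties, [K, IV.3], now give:

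(4.3) **COROLLARY** *For $2\le g\le16$ the space $\mathcal M_g$ is rationally connected. Any finite set of points of $\overline{\mathcal M}_g$ lies on an irreducible rational curve, and a smooth projective model of $\mathcal M_g$ has no non zero section of $(\Omega^1)^{\otimes m}$ for $m\ge1$.*

**5. The unirationality of $\mathcal M_{14,3}$.** We use the construction of [V] in the following form. In the arXiv version see theorems 1.2 and 5.16, and sections 2 and 6.

(5.1) **THEOREM** (Verra) *There is an irreducible unirational family $\mathcal B$ of smooth curves $B\subset\mathbf P^6$, of degree 14 and genus 8, such that $I_B=H^0(\mathcal I_B(2))$ has dimension 7 and generates the ideal of $B$. Consider the pairs $(B,V)$, where $V\subset I_B$ has dimension 5. On a dense open set $\mathcal G$ of such pairs, $V$ defines a nodal curve $B\cup C$, where $C$ is smooth and irreducible of degree 18 and genus 14 and meets $B$ in 28 points. The induced map $\mathcal G\to\mathcal M_{14}$ is dominant.*

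Let $q:\mathbf C^7\to I_B^*$ be the quadratic map given by evaluation. Let $q(u,w)$ be the associated symmetric bilinear map, so that $q(u,u)=q(u)$. For $(B,V)\in\mathcal G$ and $[\xi]\notin B$ we have
$$[\xi]\in C\iff q(\xi)\in V^\perp .$$
Away from $B\cap C$, the space $I_B$ cuts on $C$ a base-point-free pencil of degree $36-28=8$. Hence $C$ dominates the line $\mathbf P(V^\perp)$. Since this line is general, $q$ is dominant. By generic smoothness the linear map
$$q(u,\cdot)=\tfrac12\,dq_u:\mathbf C^7\to I_B^*$$
is invertible for general $u$. A general point of $\mathbf P^6$ lies on $C$ for some $(B,V)\in\mathcal G$: take for $\mathbf P(V^\perp)$ a general line through its image.

(5.2) **THEOREM** *$\mathcal M_{14,3}$ is unirational.*

PROOF Let $\mathcal Y$ be the family of all $(B,V,x,y,z)$ with $(B,V)\in\mathcal G$ and $x,y,z\in C$. It is irreducible and dominates $\mathcal M_{14,3}$. We construct a dominant rational map from $\mathcal B\times\mathbf C^7\times\mathbf C^7$ to $\mathcal Y$.

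Given $(B,\xi,u)$ with $q(u,\cdot)$ invertible, let $w$ be the solution of the *linear* system
$$4\,q(u,w)=q(\xi).$$
Put $\eta=u+w$ and $\zeta=u-w$. Then
$$q(\eta)-q(\zeta)=q(\xi).\tag{5.3}$$
Let $\Omega$ be the open set where these three vectors are pairwise independent and their common annihilator $V$, which then has dimension 5, satisfies $(B,V)\in\mathcal G$. We obtain a morphism
$$\rho:\Omega\to\mathcal Y,\qquad(B,\xi,u)\mapsto(B,V,[\xi],[\eta],[\zeta]).$$
It suffices to show that its image contains a non empty Euclidean open set. This also proves that $\Omega$ is not empty.

Choose a general point $o$ of the locus $y=z$ in $\mathcal Y$. On a small Euclidean neighborhood $U$ of $o$, choose continuous lifts $\xi_0,\eta_0,\zeta_0\in\mathbf C^7$ of $x,y,z$, with $\eta_0=\zeta_0$ at $o$. At $o$ the map $q(\eta_0,\cdot)$ is invertible, and $q(\xi_0),q(\zeta_0)$ form a basis of $V^\perp$. So on $U$ we can write
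$$q(\eta_0)=\alpha\,q(\xi_0)+\beta\,q(\zeta_0),$$
where $\alpha,\beta$ are continuous, $\alpha(o)=0$ and $\beta(o)=1$. Put
$$\xi=\sqrt\alpha\,\xi_0,\qquad\eta=\eta_0,\qquad\zeta=\sqrt\beta\,\zeta_0,$$
taking either square root of $\alpha$ and the square root of $\beta$ which is close to 1. Then 5.3 holds.

The vector $u=(\eta+\zeta)/2$ is close to $\eta_0(o)$. Hence, after shrinking $U$, the map $q(u,\cdot)$ is invertible. By 5.3 the solution of $4q(u,w)=q(\xi)$ is $w=(\eta-\zeta)/2$. Thus every point of $U$ with $\alpha\ne0$ is of the form $\rho(B,\xi,u)$ with $(B,\xi,u)\in\Omega$. These points form an open set, which is not empty because $C\to\mathbf P(V^\perp)$ is not constant. ∎

**6. The rational connectedness of $\mathcal M_{15,2}$.** In this section $X=\overline{\mathcal M}_{15,2}$. We prove the following

(6.1) **THEOREM** *$\mathcal M_{15,2}$ and $\mathcal M_{15,1}$ are rationally connected.*

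We need two subvarieties of $X$. Given a 3-pointed stable curve of genus 14, join its first two points by a smooth rational curve carrying the marking $x$, and call the third point $y$. This defines a morphism $\overline{\mathcal M}_{14,3}\to X$. Its image $\Sigma$ is unirational by 5.2.

Next let $\mathcal R$ be the family of triples $(C,A,x)$, where $(C,A)\in\mathcal H$ and $x$ is one of the 46 ramification points of $|A|$. It is irreducible, by the classical irreducibility of the Hurwitz space with ordered branch points. For general $C$ the line bundle $A$ moves in a curve, so the ramification divisor, which belongs to $|\omega_C\otimes A^2|$, moves too. Hence $\mathcal R$ dominates $\mathcal M_{15,1}$. Both spaces have dimension 43.

Consider the finite cover of $\mathcal R$ given by the choice of a point $y\ne x$ in the divisor of $|A|$ through $x$. Choose one of its irreducible components, and let $T\subset X$ be the closure of its image. Then $T$ is a prime divisor dominating $\mathcal M_{15,1}$.

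(6.2) **LEMMA** *A general point of $T$ is joined by a rational curve to a point of $\Sigma$.*

PROOF Let the point come from $(C,A,x,y)$, and let $f:S\to\mathbf P^2$ be as in 3.1. The ramification divisor $R\in|K_S+3C|$ cuts on $C$ the 46 ramification points of $|A|$, and these have distinct images. Since $C$ is ample and general in its net, $R$ is reduced and maps birationally onto the branch curve. Let $R_x$ be the component of $R$ through $x$.

We claim that $f(R_x)$ is not a line. Since $\mathcal R$ is irreducible and $(C,A)$ is general, the numbers $C\cdot R_x$ and $K_S\cdot R_x$ are the same for all 46 choices of $x$. If $f(R_x)$ were a line, we would have $C\cdot R_x=1$. Then $R$ would have 46 components, all of the same degree in $\mathbf P^6$. But $K_S\cdot R=16+3\cdot19=73$ is not divisible by 46. This proves the claim.

The point $x$ is general on $R_x$, so $f(x)$ is a smooth point of the branch curve and is not a flex. Let $\ell$ be the tangent line there, and put $C_0=f^*\ell$. As $x$ moves on $R_x$, the line $\ell$ moves. So by 3.1(2) the curve $C_0$ is integral with at most one singular point.

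In suitable analytic coordinates at $x$ and $f(x)$ we have $f(u,w)=(u,w^2)$. The curve $C_0$ has local equation $w^2-cu^2+(\text{order}\ge3)$ with $c\ne0$. The smooth curve $C$ has local equation $u+(\text{order}\ge2)$. Thus the total space of the pencil spanned by $C_0$ and $C$ has local equation
$$w^2-cu^2+tu+(\text{order}\ge3)=0 .$$
This is an ordinary double point. Blowing it up replaces the node $x$ of $C_0$ by a smooth conic joining its two branches. The section $u=w=0$ meets this conic at a third point. The base point $y$ is a smooth point of $C_0$. Hence the pencil, marked by $x$ and $y$, is a rational curve in $X$ through $(C,x,y)$ whose value at $t=0$ lies in $\Sigma$. ∎

It remains to show that the curve $\Gamma_2$ of section 3 meets $T$. We use the theorem of Eisenbud and Harris on pointed Brill–Noether divisors, [EH2, Theorem 4.1]; see also [L] and [FT]. We state the case we need, in which the adjusted Brill–Noether number is $1-2=-1$.

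(6.3) **THEOREM** (Eisenbud–Harris) *Consider the locus of $(C,x)\in\mathcal M_{15,1}$ such that some $g^1_9$ on $C$ has a member containing $3x$. The closure in $\overline{\mathcal M}_{15,1}$ of a divisorial component of this locus has class $\mu\,\mathrm{BN}+\nu\,\mathrm W$ with $\mu,\nu\ge0$. Here*
$$\mathrm{BN}=18\lambda-\tfrac83\delta_{irr}-\cdots,\qquad \mathrm W=-\lambda+120\psi-\cdots$$
*are the Brill–Noether and Weierstrass classes, and the dots stand for boundary classes of reducible curves.*

(6.4) **LEMMA** $T\cdot\Gamma_2>0$.

PROOF Let $\omega_1,\omega_2$ be the pull-backs of $\psi$ by the two projections $X\to\overline{\mathcal M}_{15,1}$. Let $\Delta_{12}$ be the boundary divisor where the two markings lie on a rational tail. Write
$$T\equiv a\lambda+b_1\omega_1+b_2\omega_2-c\,\delta_{irr}-e\,\delta_{12}+\cdots,$$
where the dots stand for the remaining boundary classes, and put $b=b_1+b_2$.

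*Restriction to $\Delta_{12}$.* Let $\sigma:\overline{\mathcal M}_{15,1}\to X$ be the section with image $\Delta_{12}$. We have $\sigma^*\omega_i=\psi$ and $\sigma^*\delta_{12}=-\psi$. So $E=\sigma^*T$ is an effective $\mathbf Q$-divisor with
$$E\equiv a\lambda+(b+e)\psi-c\,\delta_{irr}+\cdots .$$
Let $\Gamma_1$ be the pencil obtained from $\Gamma_2$ by forgetting $y$. By 3.2 it has degrees $22,1,145$ on $\lambda,\psi,\delta_{irr}$, and degree 0 on the other boundary classes. Therefore
$$T\cdot\Gamma_2=E\cdot\Gamma_1-e,\qquad\mathrm{BN}\cdot\Gamma_1=\tfrac{28}3,\qquad\mathrm W\cdot\Gamma_1=98 .$$

The relative variety of linear series $g^1_9$ is proper over $\mathcal M_{15}$. Hence, if $C$ is smooth and $\sigma(C,x)\in T$, some $g^1_9$ on $C$ has a member containing $3x$. So each component of $E$ is either a boundary divisor or a divisor as in 6.3. A boundary divisor has $\psi$-coefficient 0 and non negative degree on $\Gamma_1$. A divisor as in 6.3 has $\psi$-coefficient $120\nu$ and degree at least $98\nu$. Summing over the components, we obtain
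$$b+e\ge0,\qquad T\cdot\Gamma_2\ \ge\ \tfrac{98}{120}(b+e)-e=\tfrac1{60}(49b-11e).\tag{6.5}$$

*Restriction to $C\times C$.* Let $C$ be a smooth curve of genus 15. On $C\times C$, let $F_1,F_2$ be the fibre classes, $K_1,K_2$ the pull-backs of $\omega_C$, and $\Delta$ the diagonal. The class of $T$ restricts to
$$N=b_1K_1+b_2K_2-e\Delta .$$
For general $C$, a fixed positive multiple of $N$ is represented by a non zero effective divisor. Thus $N\cdot(F_1+F_2)=28b-2e>0$, and in particular $(b,e)\ne(0,0)$. By semicontinuity that multiple of $N$ is effective for every smooth $C$.

Following an idea of Kouvidakis, [Ko], we now take for $C$ a simply branched cover of $\mathbf P^1$ of degree 6. Its monodromy is the full symmetric group, so the curve $G$ residual to $\Delta$ in $C\times_{\mathbf P^1}C$ is irreducible. Its numerical class is $6(F_1+F_2)-\Delta$. Since $G^2=72-24-28=20>0$, the curve $G$ is nef. We have $K_i\cdot G=140$ and $\Delta\cdot G=40$, so $N\cdot G\ge0$ gives
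$$7b-2e\ge0.\tag{6.6}$$

Finally
$$49b-11e=\tfrac73(b+e)+\tfrac{20}3(7b-2e).$$
Both summands are non negative by 6.5 and 6.6. They cannot both vanish, since $(b,e)\ne(0,0)$. Hence $T\cdot\Gamma_2>0$. ∎

PROOF OF THEOREM 6.1 A general point of $X$ lies on a rational curve $\Gamma_2$, which meets $T$ by 6.4. So $T$ is horizontal by 1.3(2). By 6.2 and 1.3(2), $\Sigma$ is horizontal too. Since $\Sigma$ is unirational, $X$ is rationally connected by 1.3(3). The same then holds for its image $\overline{\mathcal M}_{15,1}$. ∎

(6.7) **REMARK** Theorem 6.1 gives a second way to pass from 4.1 to 4.2, without the inequalities 2.1. The divisor $\Delta_0\subset\overline{\mathcal M}_{16}$ is horizontal by 2.2, and it is rationally connected because it is an image of $\overline{\mathcal M}_{15,2}$. So 1.3(3) applies.
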